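\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\RN}{\mathbb{R}^N}
\newcommand{\eps}{\varepsilon}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Ee}{\mathbb{E}_\eps}
\newcommand{\Hn}{\mathcal{H}^{N-1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sign}{sign}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{propo}[lemma]{Proposition}
\newtheorem{defi}[lemma]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Fractional Cahn-Hilliard equations and motion by mean curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the sharp interface limit of the fractional Cahn-Hilliard
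system with Dirichlet conditions of solid type, when the energy is the
Ginzburg-Landau functional and the chemical potential diffuses through
$(-\Delta)^s$, $0<s<1/2$. Although the equation is nonlocal and has no
comparison principle, the limit is the classical mean curvature flow.
In every dimension, and for arbitrary data of bounded energy, the energy
densities subconverge for all times to an integral Brakke flow. No
convergence of the energies is assumed. For well-prepared data the
solutions converge to the level set flow, also past singularities.
Finally, we prove that for $s>1/2$ no time scale produces this limit.
\end{abstract}

\maketitle

\section{Introduction}

Given a smooth bounded domain $\Omega\subset\RN$, $N\ge2$, an order
$s\in(0,1)$ and a small parameter $\eps>0$, we study the problem
\begin{alignat}{2}
 &\partial_t u+\beta_\eps(-\Delta)^s w=0 &\quad&\text{in }\Omega\times(0,+\infty),\label{eq:1}\\
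 &w=-\eps\Delta u+\eps^{-1}W'(u) &&\text{in }\Omega\times(0,+\infty),\label{eq:2}\\
 &u(\cdot,0)=u_{0,\eps} &&\text{in }\Omega,\label{eq:3}\\
 &u=w=0 &&\text{in }\RN\setminus\Omega.\label{eq:4}
\end{alignat}
Here $W$ is a double-well potential, $\eps$ is the width of the
interfaces, and $\beta_\eps>0$ fixes the time scale.

Akagi, Schimperna and Segatti \cite{ASS,ASS2} introduced a family of
systems of this form, with $(-\Delta)^\sigma$ in the second equation,
which connects the Cahn-Hilliard, Allen-Cahn and porous medium equations.
Problem \eqref{eq:1}-\eqref{eq:4} is the edge $\sigma=1$ of that family.
It joins the Allen-Cahn equation ($s=0$) to the Cahn-Hilliard equation
($s=1$), and its periodic version was studied by Ainsworth and Mao
\cite{AM}. The two endpoints move interfaces in entirely different ways.
Our aim is to find where, between them, the law of motion changes.

\smallskip
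For the Allen-Cahn equation the limit $\eps\searrow0$ is understood for
all times. Evans, Soner and Souganidis \cite{ESS} proved convergence to
the level set mean curvature flow. Ilmanen \cite{Ilm} proved convergence
to a Brakke flow, and Tonegawa \cite{Ton} showed that this flow is
integral. All these proofs use the maximum principle. The limit of the
Cahn-Hilliard equation is the nonlocal Mullins-Sekerka flow. Convergence
was proved by Alikakos, Bates and Chen \cite{ABC} while that flow is
smooth, and by Chen \cite{Chen} globally, in a varifold sense which does
not determine the evolution.

For intermediate orders, the scaling arguments of Rutenberg and Bray
\cite{RB} predict that a mobility with symbol $|k|^{2s}$ leaves the
Allen-Cahn growth law unchanged when $2s<1$. We know of no rigorous sharp
interface limit in this range, even for smooth flows. Limits of fractional
Allen-Cahn equations are obtained by comparison arguments (see \cite{HP}
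and its references), which do not apply to an equation of order $2+2s$.
Mean curvature flow with an effective mobility also arises from the local
Cahn-Hilliard/Allen-Cahn model of Karali and Katsoulakis \cite{KK}.

\smallskip
We prove that the theorems of Ilmanen, Tonegawa and
Evans-Soner-Souganidis extend to the whole range $0<s<1/2$, with
$\beta_\eps=\alpha\eps^{2s-1}$ and an explicit constant $\alpha$
(Theorems~\ref{th:brakke} and~\ref{th:level}). The dimension, the time
interval and the growth exponent of $W$ are arbitrary. We also show that
the conclusion fails for $s>1/2$, whatever $\beta_\eps$ is
(Theorem~\ref{th:sharp}). Thus the Allen-Cahn behavior, obtained in
\cite{ASS} as $s\searrow0$, persists at the level of interfaces up to
$s=1/2$ and no further. We do not treat the borderline value $s=1/2$, nor
the fractional energies $\sigma<1$.

\smallskip
In the absence of a maximum principle, the usual tool is a bound on the
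diffuse Willmore energy $\eps^{-1}\int w^2$. This is the hypothesis of
R\"oger and Sch\"atzle \cite{RS} and of Mugnai and R\"oger \cite{MR} for
$N\le3$, and of the recent preprint \cite{Will} in higher dimensions. Such
a bound is not available here. Formally $w$ decays like
$(d/\eps)^{2s-1}$ at distance $d$ from the interface, so the bound should
even be false for $s\ge1/4$. We replace it by a splitting of the force
$w\nabla u$ into a field bounded in $L^1$ and the gradient of a
polynomially small pressure (Lemma~\ref{l:force}). The analysis at a
fixed time then has the same three steps as in \cite{Will}: a
quantitative discrepancy estimate, a monotonicity formula with errors, and
slicing. We claim no novelty for this scheme, but we give full proofs,
since our hypothesis is weaker.

The main difficulty is the law of motion. Equation \eqref{eq:1} gives no
pointwise relation between $\partial_tu$ and $w$, and the dissipation has
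no sign once it is localized. Moreover, Brakke's inequality needs the
exact mobility, also where several sheets collapse. We show that the
nonlocal part of the localized dissipation vanishes (Lemma~\ref{l:bulk}).
We then compute the weak limits of $\partial_t u$ and
$(-\Delta)^{s/2}w$ across the interface, by a two-scale convergence whose
fast variable is defined by the solution itself. This device is inspired
by \cite{AMu,All92,Hut}.

\smallskip
Section~\ref{s:not} fixes the notation and lists the results that we
quote. The theorems are stated in Section~\ref{s:main}.
Section~\ref{s:est} contains the estimates coming from the evolution, and
Section~\ref{s:int} the analysis at a fixed time. The proofs are completed
in Section~\ref{s:lim}.

\section{Notation and preliminaries}\label{s:not}

\subsection{The functional framework}
As in \cite{ASS}, let $\X$ be the space of functions of $H^s(\RN)$
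vanishing outside $\Omega$, with norm
$\|g\|_\X=\|(-\Delta)^{s/2}g\|_2$. Here $\|\cdot\|_r$ is the norm of
$L^r(\RN)$. Then $H^1_0(\Omega)\subset\X\subset L^2(\Omega)\subset\X'$,
the middle embedding is compact, and $C_c^\infty(\Omega)$ is dense in
$\X$. If $\phi$ is bounded and Lipschitz, then
\begin{equation}\label{comm}
 \|(-\Delta)^{s/2}(\phi g)-\phi(-\Delta)^{s/2}g\|_2\le C_\phi\|g\|_2,
\end{equation}
because the kernel of the commutator is bounded by
$C_\phi\min\{1,|x-y|\}|x-y|^{-N-s}$.

\subsection{The potential and the profile}
We take the coercive potentials of \cite{ASS}, normalized to vanish at
the wells $\pm1$:
\[
 W(r)=\frac{|r|^p}{p}-\frac{r^2}{2}+\frac12-\frac1p,\qquad p\in(2,\infty).
\]
Let $q:\R\to(-1,1)$ solve $q'=\sqrt{2W(q)}$, $q(0)=0$. Put
$c_0=\int_\R (q')^2$ and
\[
 G(r)=\frac1{c_0}\int_{-1}^{\bar r}\sqrt{2W},\qquad
 \bar r=\max\{-1,\min\{r,1\}\}.
\]
Then $0\le G\le1$, $G(0)=1/2$ and $|r-(2G(r)-1)|^2\le CW(r)$. The function
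$q'$ decays exponentially and has integral $2$. Hence
$\vartheta:=|\partial_z|^{-s}q'$ lies in $L^2(\R)$ exactly when $s<1/2$,
and in that case we set
\begin{equation}\label{alpha}
 \alpha=\frac1{c_0}\int_\R\vartheta^2\dd z .
\end{equation}

\subsection{Varifolds and level sets}
All varifolds have dimension $N-1$. A varifold $\mathsf V$ with weight
$\mu$ has mean curvature $H$ if
$\delta\mathsf V(X)=-\int H\cdot X\dd\mu$ for all compactly supported
smooth fields $X$. An \emph{integral Brakke flow} in an open set is a
family of Radon measures $\mu_t$ with two properties. First, for a.e.~$t$,
$\mu_t$ is the weight of an integral varifold with mean curvature $H$,
and $H\in L^2_{\rm loc}(\mu_t\dd t)$. Second,
\begin{equation}\label{brakke}
 \int\phi\dd\mu_t\,\Big|_{t=t_1}^{t=t_2}\le
 \int_{t_1}^{t_2}\!\!\int\big(\partial_t\phi+\nabla\phi\cdot H-\phi|H|^2\big)\dd\mu_t\dd t
\end{equation}
for all $t_1<t_2$ and all $\phi\ge0$ of class $C^1$ with compact support.
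We quote three results.

\begin{itemize}
\item[(A)] \cite[5.5]{All72} A varifold with locally bounded first
variation, whose weight $\mu$ has positive upper $(N-1)$-density
$\mu$-a.e., is rectifiable.
\item[(B)] (\cite{All86}; see also \cite{DDG}.) Let $B$ be a Euclidean
ball and let $g_k\ge0$ be bounded in $L^1(B)$. Suppose that
$\nabla g_k=\Div A_k+a_k$, with $A_k\to0$ in $L^1(B)$ and $a_k$ bounded in
$L^1(B)$. Then $\{g_k\}$ is precompact in $L^1_{\rm loc}(B)$.
\item[(C)] \cite{CGG,ES} For every continuous $\varphi_0$ which is constant
outside a compact set, the equation
$\partial_t\varphi=|\nabla\varphi|\Div(\nabla\varphi/|\nabla\varphi|)$ has
a unique viscosity solution of the same kind with $\varphi(0)=\varphi_0$.
The sets $\Gamma_t=\{\varphi(t)=0\}$ agree with the smooth mean curvature
flow of $\Gamma_0$ while the latter exists. By \cite[10.7]{Ilm94} (see also
\cite{HW}), an integral Brakke flow $(\mu_t)_{t\ge0}$ in $\RN$ with
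$\supp\mu_0\subset\Gamma_0$ satisfies $\supp\mu_t\subset\Gamma_t$.
\end{itemize}

\section{Assumptions and main results}\label{s:main}

The energy and the energy measures are
\[
 \Ee(u)=\frac1{c_0}\int_\Omega\Big(\frac\eps2|\nabla u|^2+\frac{W(u)}\eps\Big)\dd x,
 \qquad
 \mu^\eps_t=\frac1{c_0}\Big(\frac\eps2|\nabla u_\eps(t)|^2+\frac{W(u_\eps(t))}\eps\Big)\dd x\res\Omega .
\]
We let $\eps\in(0,1)$ run through a sequence tending to $0$, and we assume
\begin{equation}\label{data}
 u_{0,\eps}\in H^1_0(\Omega)\cap L^p(\Omega),\qquad \Ee(u_{0,\eps})\le E_0 .
\end{equation}

\begin{defi}
A weak solution is a pair $(u_\eps,w_\eps)$ such that, for all $T>0$,
\[
 u_\eps\in L^\infty(0,T;H^1_0\cap L^p)\cap H^1(0,T;\X'),\qquad
 w_\eps\in L^2(0,T;\X),
\]
which satisfies \eqref{eq:3} and, for a.e.~$t$, equation \eqref{eq:1} in
$\X'$ and equation \eqref{eq:2} in $(H^1_0\cap L^p)'$.
\end{defi}

Since $\|g\|_2^2\le C\|g\|_{\X'}\|\nabla g\|_2$ on $H^1_0$, the functional
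$\Ee+C_\eps\|\cdot\|_{\X'}^2$ is convex and lower semicontinuous on $\X'$.
The problem is the gradient flow of $c_0\beta_\eps\Ee$ in that space. By
\cite{Bre}, it has a unique weak solution, and
\begin{equation}\label{enid}
 \Ee(u_\eps(t))+\frac{\beta_\eps}{c_0}\int_0^t\|w_\eps\|_\X^2=\Ee(u_{0,\eps})
 \qquad\text{for all }t\ge0.
\end{equation}

\begin{theorem}[from Cahn-Hilliard to Brakke flow]\label{th:brakke}
Let $s\in(0,1/2)$ and $\beta_\eps=\alpha\eps^{2s-1}$, and assume
\eqref{data}. Then there are a subsequence, a function
$\chi\in C^{1/2}([0,\infty);L^1(\Omega))$ with values in $\{0,1\}$, and
measures $\mu_t$ on $\overline\Omega$ such that:
\begin{itemize}
\item[(i)] $u_\eps\to2\chi-1$ in $C([0,T];L^1(\Omega))$ for all $T$. For
every $t>0$, $\mu_t^\eps\to\mu_t$ weakly star on $\overline\Omega$, and
\begin{equation}\label{lower}
 \mu_t\ge|\nabla\chi(t)|\res\Omega+\tfrac12\Hn\res\partial\Omega .
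\end{equation}
\item[(ii)] $(\mu_t\res\Omega)_{t>0}$ is an integral Brakke flow in
$\Omega$, and $\int_0^\infty\!\int_\Omega|H|^2\dd\mu_t\dd t\le E_0$.
\item[(iii)] With $H=0$ on $\partial\Omega$, inequality \eqref{brakke}
holds on $\overline\Omega$ for $0<t_1<t_2$ and for every $\phi\ge0$ of class
$C^1$ which equals a constant outside a compact subset of $\Omega$.
\end{itemize}
\end{theorem}

Next, let $E$ be a smooth bounded open set whose closed convex hull
$\mathcal K$ lies in $\Omega$. We call the data \emph{well prepared} for
$E$ if
\begin{equation}\label{wp}
 u_{0,\eps}\to2\cdot\one_E-1\ \text{ in }L^1(\Omega),\qquad
 \Ee(u_{0,\eps})\to\Hn(\partial E)+\tfrac12\Hn(\partial\Omega).
\end{equation}
The last term is the energy of the boundary layer forced by \eqref{eq:4}.
Such data exist, by \cite{ORS}. Let $\varphi$ and $\Gamma_t$ be given by
(C), with $\varphi_0>0$ in $E$ and $\varphi_0<0$ outside $\overline E$.

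\begin{theorem}[convergence past singularities]\label{th:level}
In the setting of Theorem~\ref{th:brakke}, assume \eqref{wp}. Then, for
every $t>0$ and without extracting a subsequence,
\[
 u_\eps(t)\to\sign\varphi(t)\ \text{ in }L^1(\Omega\setminus\Gamma_t),
 \qquad \mu^\eps_t\to0\ \text{ on compact subsets of }\Omega\setminus\Gamma_t .
\]
As long as the flow of $\partial E$ is smooth,
$\mu^\eps_t\to\Hn\res\Gamma_t+\frac12\Hn\res\partial\Omega$.
\end{theorem}

\begin{theorem}[the threshold is sharp]\label{th:sharp}
Let $s\in(1/2,1)$ and $x_0\in\Omega$. There is no sequence $\beta_\eps>0$
such that, for all small $R$, the conclusions of Theorem~\ref{th:level}
hold for some data which are well prepared for $B_R(x_0)$.
\end{theorem}

\section{Uniform estimates}\label{s:est}

Until \S\ref{ss:sharp} we work under the hypotheses of
Theorem~\ref{th:brakke}. We drop the index $\eps$. Constants never depend
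on $\eps$ or $t$.

\subsection{Rescaled quantities}
Set $\dd m=\dd x/(c_0\eps)$, and let $\|\cdot\|$ be the norm of $L^2(m)$.
Write $D=\eps\nabla$ and $|D|^r=\eps^r(-\Delta)^{r/2}$. Put
\[
 f=\eps w,\quad v=\eps\partial_tu,\quad \omega=|D|^sw,\quad
 e=\tfrac12|Du|^2+W(u),\quad \xi=\tfrac12|Du|^2-W(u).
\]
The function $\omega$ lives on $\RN$. The functions $e$, $D^2u$ and the
\emph{discrepancy} $\xi$ are considered only in $\Omega$. Thus
$\mu^\eps_t=e\,m$, and the system reads
\begin{equation}\label{sys}
 f=W'(u)-D\cdot Du\ \text{ in }\Omega,\qquad
 \int vg\dd m=-\alpha\int\omega\,|D|^sg\dd m\quad\text{for all }g\in\X .
\end{equation}
By \eqref{enid} and the embedding $\X\subset L^2(\Omega)$,
\begin{equation}\label{en}
 \mu_t^\eps(\Omega)+\alpha\int_0^t\|\omega\|^2\le E_0,\qquad
 \|w\|_\X=c_0^{1/2}\eps^{1/2-s}\|\omega\|,\qquad
 \|f\|\le C\eps^{1/2}\|\omega\| .
\end{equation}
Testing the first equation of \eqref{sys} with truncations of $W'(u)$, and
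using $W''\ge-1$, we get $\|W'(u)\|^2\le\|f\|^2+2\|Du\|^2$. By elliptic
regularity, for a.e.~$t$,
\begin{equation}\label{H2}
 \|W'(u)\|+\|D^2u\|\le C(1+\|f\|).
\end{equation}

\subsection{The time derivative}
\begin{lemma}\label{l:time}
With $\tau(t)=\min\{1,t/\eps^2\}$, we have
\begin{gather}
 \int_0^\infty\tau\int\big(|Dv|^2+(1+|u|^{p-2})v^2\big)\dd m\dd t\le C,\label{action}\\
 \int_{t_1}^{t_2}\|v\|\dd t\le C\big(\sqrt{t_2-t_1}+\eps\big)
 \qquad\text{for }0\le t_1<t_2.\label{holder}
\end{gather}
\end{lemma}

\begin{proof}
Let $\|d\|_*=\sup\{\int dg\dd m: g\in\X,\ \||D|^sg\|\le1\}$. Then
$\|v\|_*=\alpha\|\omega\|$, and
\begin{equation}\label{interp}
 \|d\|^2\le\|d\|_*(\|d\|+\|Dd\|)\qquad\text{for }d\in H^1_0(\Omega).
\end{equation}
Take $d=\eps(u(t+h)-u(t))/h$, and let $\tilde d$ be the same quotient for
$|u|^{p-2}u$. From \eqref{sys},
\[
 \frac{\eps^2}{2\alpha}\frac{\mathrm d}{\mathrm dt}\|d\|_*^2+\|Dd\|^2
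 +\int\tilde d\,d\dd m+\|d\|^2=2\|d\|^2\le\frac12\|Dd\|^2+C\|d\|_*^2 .
\]
Multiply by $\tau$ and integrate. We have $\eps^2\tau'\le1$ and
$\int_0^\infty\|d\|_*^2\le\int_0^\infty\|v\|_*^2\le C$, so \eqref{action}
follows as $h\searrow0$. Then \eqref{interp} gives
$\int_0^\infty\tau^{1/2}\|v\|^2\le C$. Since
$\int_{t_1}^{t_2}\tau^{-1/2}\le t_2-t_1+2\eps^2$, this implies
\eqref{holder}.
\end{proof}

\subsection{Localization of the dissipation}
Let $\tilde w=\eps^{s-1/2}w$, which is bounded in $L^2(0,\infty;\X)$. For
$\phi$ bounded in $C^1$, \eqref{H2} and \eqref{action} justify the identity
\begin{equation}\label{locen}
 \frac{\mathrm d}{\mathrm dt}\int\phi\dd\mu^\eps_t
 =\int\big(e\,\partial_t\phi-v\,\nabla\phi\cdot Du+\phi\,wv\big)\dd m
 \qquad\text{on }(0,\infty).
\end{equation}
Taking $g=\phi w$ in \eqref{sys} and using \eqref{comm}, we find
\begin{equation}\label{locdis}
 \Big|\int\phi\,wv\dd m+\alpha\int\phi\,\omega^2\dd m\Big|
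 \le C_\phi\|\omega\|\,\|\tilde w\|_2 .
\end{equation}
The energy estimate only shows that this error is bounded in
$L^1(0,\infty)$. The next lemma shows that it vanishes for positive times.

\begin{lemma}\label{l:bulk}
$\tilde w\to0$ in $L^2(t_1,t_2;L^2(\Omega))$ whenever $0<t_1<t_2<\infty$.
\end{lemma}

\begin{proof}
Let $\kappa=W''(1)>0$ and $g\in C_c^\infty(\Omega)$. Then
\[
 \frac{\mathrm d}{\mathrm dt}\int fg\dd x=\kappa\int g\,\partial_tu\dd x+r,
 \qquad r=c_0\int\big((W''(u)-\kappa)g-\eps^2\Delta g\big)v\dd m .
\]
Since $|W''(u)-\kappa|^2\le CW(u)(1+|u|^{p-2})$, the function $r$ is
bounded in $L^2(\eps^2,\infty)$ by \eqref{action}. For
$y=\int\tilde wg\dd x$, equation \eqref{eq:1} turns this identity into
\[
 \eps^{2-2s}y'+\kappa\alpha\,(\tilde w,g)_\X=\eps^{1/2-s}r .
\]
Multiply by $\zeta y$, with $0\le\zeta\in C_c^\infty(0,\infty)$, and
integrate by parts. As $y$ is bounded in $L^2$, we obtain
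\[
 \int_0^\infty\zeta\,(\tilde w,g)_{L^2}\,(\tilde w,g)_\X\dd t\to0 .
\]
By density this holds for all $g\in\X$. We apply it to the
$L^2$-orthonormal eigenfunctions $g_j$ of $(-\Delta)^s$ in $\X$, whose
eigenvalues $\ell_j>0$ increase to infinity. It gives
$\int\zeta(\tilde w,g_j)_{L^2}^2\to0$ for each $j$. We conclude from
$\|\tilde w\|_2^2\le\sum_{j<J}(\tilde w,g_j)^2_{L^2}+\ell_J^{-1}\|\tilde w\|_\X^2$.
\end{proof}

\subsection{Compactness}\label{ss:comp}
We have $|\nabla G(u)|\dd x\le\mu^\eps_t$ and
$\int|\partial_tG(u)|\dd x\le C\|v\|$. By \eqref{holder} and Ascoli's
theorem, along a subsequence $G(u)\to\chi$ in $C([0,T];L^1(\Omega))$ for
all $T$, and $\chi$ is $\frac12$-H\"older in time. Since
$\int_\Omega W(u)\dd x\le C\eps$, the function $\chi$ takes the values $0$
and $1$, and $u\to2\chi-1$.

By \eqref{locen} and \eqref{locdis}, the functions
$t\mapsto\int\phi\dd\mu_t^\eps$ are bounded in $BV_{\rm loc}(0,\infty)$.
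Helly's theorem, applied to a countable dense set of $\phi$, gives
$\mu^\eps_t\to\mu_t$ for all $t>0$ along a further subsequence. As
$G(u)=1/2$ outside $\Omega$, lower semicontinuity of the total variation
in $\RN$ yields \eqref{lower}. This proves Theorem~\ref{th:brakke}(i).

\subsection{The force on the interface}
For $\phi\in C^1_c(\RN)$ and $y\in\RN$ we have
\begin{equation}\label{transl}
 \|(\phi u)(\cdot+y)-\phi u\|_2^2\le C_\phi\big(1+\mu^\eps_t(\supp\phi)\big)|y| .
\end{equation}
For $|y|\le\eps$ this follows from the bound on $\eps\int|\nabla u|^2$.
For $|y|>\eps$, write $u=(2G(u)-1)+r$. The first term is bounded in
$L^\infty\cap BV$, and $r^2\le CW(u)\one_\Omega$.

Let $\rho_h$ be the Gaussian kernel at scale $h$. By \eqref{transl},
\begin{equation}\label{moll}
 \|\phi u-\rho_h*(\phi u)\|_2^2+h^2\|\nabla\rho_h*(\phi u)\|_2^2
 \le C_\phi\big(1+\mu^\eps_t(\supp\phi)\big)h .
\end{equation}
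Let $X\in C^1_c(\Omega;\RN)$, and convolve
$X\cdot\nabla u=\Div(uX)-u\Div X$ with $\rho_h$. Using \eqref{moll} for
$h\le1$ and Young's inequality for $h\ge1$, we get
\begin{equation}\label{lowfreq}
 \int_{|k|\le1/h}\big|\widehat{X\cdot\nabla u}\big|^2\dd k
 \le C_X\big(1+\mu^\eps_t(\supp X)\big)\min\{h^{-1},h^{-N}\}.
\end{equation}

The stress tensor $\mathsf S=eI-Du\otimes Du$ lies in $W^{1,1}(\Omega)$
for a.e.~$t$, and
\begin{equation}\label{stress}
 \Div\mathsf S=w\,Du,\qquad \tr\mathsf S=(N-1)e-\xi .
\end{equation}

\begin{lemma}\label{l:force}
For a.e.~$t$ there are $P\in W^{1,1}(\RN)$ and $F\in L^1(\RN;\RN)$ such that
\[
 \Div\Big(\frac{\mathsf S}{c_0\eps}-PI\Big)=F\ \text{ in }\Omega,\qquad
 \|F\|_1\le C\|\omega\|,\qquad \|P\|_1\le C\eps^{1/2-s}\|\omega\| .
\]
\end{lemma}

\begin{proof}
Let $h_j=2^j\eps$, and let $J$ satisfy $h_J\in[1,2)$. Split
$w=\sum_{j=0}^Jw_j$ by sharp frequency cutoffs. The piece $w_0$
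corresponds to $|k|>1/\eps$, the piece $w_j$ to $1/h_j<|k|\le2/h_j$ for
$0<j<J$, and $w_J$ to $|k|\le2/h_J$. Then
$\|w_j\|_2\le Ch_j^s\|w\|_\X$ for all $j$, and
$\|\nabla w_j\|_2\le Ch_j^{s-1}\|w\|_\X$ for $j\ge1$. With
$u_j=\rho_{h_j}*u$, set
\[
 c_0P=\sum_{j\ge1}w_j(u-u_j),\qquad
 c_0F=w_0\nabla u+\sum_{j\ge1}\big(w_j\nabla u_j-(u-u_j)\nabla w_j\big).
\]
Then $w\nabla u=c_0(\nabla P+F)$. By \eqref{moll}, with $\phi=1$ on
$\Omega$, and by \eqref{en},
\[
 \|F\|_1\le C\|\omega\|\sum_{j\ge0}2^{j(s-1/2)},\qquad
 \|P\|_1\le C\eps^{1/2-s}\|\omega\|\sum_{j\le J}h_j^{s+1/2}.
\]
Both sums are bounded, the first one because $s<1/2$.
\end{proof}

\section{Structure of the interface}\label{s:int}

In this section the time is fixed. We write
$\delta=\eps+\|f\|+\|f\|^2$. Let $\nu=Du/|Du|$, with a fixed unit vector
where $Du=0$, and put
\[
 M=D^2u-W'(u)\,\nu\otimes\nu,\qquad b=M\nu .
\]
Both $M$ and $b$ vanish on a planar profile.

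\subsection{Estimates for the discrepancy}
\begin{lemma}\label{l:tail}
For small $\eta>0$ and $0\le\phi\in C^1(\overline\Omega)$,
\[
 \int_{\{|u|\ge1-\eta\}}\phi\,e\dd m\le C\eta\int\phi\,e\dd m+C_\phi\delta .
\]
\end{lemma}

\begin{proof}
Let $g=W'$ outside $(-1+\eta,1-\eta)$, and let $g$ be continuous and
linear inside. Then $gW'\ge0$ and $|g|\le|W'|$. Inside we have
$|g'|\le C\eta$. Outside we have $g'\ge c$ and $gW'\ge cW$. Test the first
equation of \eqref{sys} with truncations of $g(u)$, multiplied by $\phi$,
and use \eqref{H2}.
\end{proof}

The next lemma is an integrated form of Modica's computation \cite{Mod}.

\begin{lemma}\label{l:disc}
Let $\phi\in C^1_c(\Omega)$. For small $\eta>0$,
\begin{equation}\label{xiplus}
 \int\phi^2\xi_+\dd m\le C(\eta+\delta/\eta).
\end{equation}
If $0\le\zeta\in C^1_c(-1,1)$ and
$0<\gamma\le\gamma_0:=\frac14\min_{\supp\zeta}W$, then
\begin{equation}\label{flat}
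 \int_{\{|\xi|<\gamma/2\}}\phi^2\zeta(u)\big(|b|^2+\gamma|M|^2\big)\dd m
 \le C\gamma\int\phi^2|\zeta'(u)||b|\dd m+C\delta .
\end{equation}
The constants depend on $\phi$ and $\zeta$, but not on $\eta$ or $\gamma$.
\end{lemma}

\begin{proof}
To prove \eqref{flat}, and \eqref{bplus}, \eqref{xiDu} below, we may
assume that $u$ is smooth, with $f$ defined by \eqref{sys}. Indeed, under
mollification $f$, $|b|$ and $|M|$ converge in $L^2_{\rm loc}$ (recall that
$D^2u=0$ a.e.\ on $\{Du=0\}$), and Fatou's lemma applies on the left.

Let $Y=D^2u\,Du-(D\cdot Du)Du$. Direct computation gives
\begin{gather*}
 D\xi=|Du|\,b,\qquad D\tfrac12|Du|^2=|Du|(b+W'\nu),\qquad Y=|Du|(b+f\nu),\\
 D\cdot Y=|D^2u|^2-(D\cdot Du)^2=|M|^2-f^2+2W'(b\cdot\nu+f).
\end{gather*}
For a Lipschitz function $g$, put $\psi=2g(\xi)/|Du|^2$. Where $Du\ne0$,
\[
 D\psi=2|Du|^{-1}\big((g'(\xi)-\psi)b-\psi W'\nu\big).
\]
The terms containing $W'$ cancel in $D\cdot(\psi Y)$, and we are left with
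\begin{equation}\label{ident}
 D\cdot(\psi Y)=\psi(|M|^2-f^2)+2(g'(\xi)-\psi)\,b\cdot(b+f\nu).
\end{equation}
Since $2b\cdot(b+f\nu)\ge|b|^2-f^2$, it follows that
\begin{equation}\label{ident2}
 D\cdot(\psi Y)\ge\psi|M|^2+(1-\psi)|b|^2-f^2
 \qquad\text{where }g'(\xi)=1\text{ and }\psi\le1 .
\end{equation}

First take $g=(\xi-\gamma)_+$. Then $\psi$ is locally Lipschitz and
$0\le\psi\le1$. On $\{\xi>\gamma\}$ the right side of \eqref{ident2} is at
least $|b|^2-f^2$. Integrate against $\phi^2$, use $|D\phi|\le C\eps$ and
Young's inequality, and let $\gamma\searrow0$. This gives
\begin{equation}\label{bplus}
 \int_{\{\xi>0\}}\phi^2|b|^2\dd m\le C(\|f\|^2+\eps^2).
\end{equation}
Next, $|Du|\,D\cdot\nu=-f-b\cdot\nu$. With the truncation $\bar u$ of $u$
to $[-1,1]$, we deduce
\[
 D\cdot\big(\bar u\,(\xi-\gamma)_+\nu\big)\ge
 \one_{\{|u|<1\}}(\xi-\gamma)_+|Du|-2\cdot\one_{\{\xi>0\}}|Du|(|b|+|f|).
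\]
Integrating against $\phi^2$ and using \eqref{bplus}, we obtain
\begin{equation}\label{xiDu}
 \int_{\{|u|<1\}}\phi^2\xi_+|Du|\dd m\le C\delta .
\end{equation}
On $\{\xi>0,\ |u|<1-\eta\}$ we have $|Du|\ge\sqrt{2W(u)}\ge c\eta$. So
\eqref{xiplus} follows from \eqref{xiDu} and Lemma~\ref{l:tail}.

Finally take $g=\min\{(\xi+\gamma)_+,2\gamma\}$ and integrate
\eqref{ident} against $\phi^2\zeta(u)$. Where $u\in\supp\zeta$ and
$g(\xi)>0$, we have $\frac12|Du|^2=\xi+W\ge3\gamma_0$, hence $\psi\le2/3$.
On $\{|\xi|<\gamma\}$ we use \eqref{ident2}, noting that $\psi\ge c\gamma$
if $|\xi|<\gamma/2$. On $\{\xi\ge\gamma\}$ the right side of \eqref{ident}
is at least $-C(|b|^2+f^2)$, which \eqref{bplus} controls. Lastly,
\[
 |\psi Y\cdot D(\phi^2\zeta(u))|\le
 \big(4\gamma\phi^2|\zeta'(u)|+C\eps|Du|\big)(|b|+|f|).
\]
Since $m(\{x\in\Omega:u\in\supp\zeta\})\le C$, this and \eqref{H2} give
\eqref{flat}.
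\end{proof}

\subsection{Rectifiability and integrality}
\begin{propo}\label{p:static}
For a.e.~$t$ the following holds. Suppose that $\|\omega(t)\|$ is bounded
along a subsequence. Then $\mu=\mu_t\res\Omega$ is the weight of an
integral varifold $\mathsf V_t$. Along that subsequence $|\xi|m\to0$
locally in $\Omega$, and the varifolds
$|Du|^2m\otimes\delta_{\nu^\perp}$ converge to $\mathsf V_t$.
\end{propo}

\begin{proof}
A rectifiable varifold is determined by its weight, so we may pass to
further subsequences. We write $\mu^\eps=\mu^\eps_t$, and constants may
depend on the bound for $\|\omega(t)\|$. By \eqref{en},
$\delta\le C\eps^{1/2}$. Let $\Theta=\xi_+m+|P|\dd x$ and
$2a=\min\{\frac14,\frac12-s\}$. By \eqref{xiplus} with $\eta=\eps^{1/4}$
and by Lemma~\ref{l:force}, $\Theta$ has mass $O(\eps^{2a})$ on compact
subsets of $\Omega$.

\smallskip
\emph{Step 1: positive density.} Fix an open set $U\Subset\Omega$, a radius
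$r_0<\dist(U,\partial\Omega)$ and $L>1$. Call $x\in U$ \emph{good} if
$\mu^\eps(B_\eps(x))\ge\eps^{N-1}/L$ and, for all $r<r_0$,
\begin{equation}\label{good}
 \Theta(B_r(x))\le\eps^a\mu^\eps(B_r(x)),\qquad
 \int_{B_r(x)}|F|\dd y\le L\mu^\eps(B_r(x)).
\end{equation}
By the Besicovitch covering theorem, \eqref{good} fails on a set of
$\mu^\eps$-measure at most $C(\eps^a+1/L)$.

The points at which the first condition fails lie in cubes $Q$, taken from
a grid of diameter $\eps/2$, on which the mean of $e$ is at most $C/L$.
Fix $\eta$. For large $L$, the function $(1-\eta/2-|u|)_+$ vanishes on at
least half of $Q$. The Sobolev-Poincar\'e inequality with exponent
$2+2/N$ then gives
\[
 |Q\cap\{|u|<1-\eta\}|\le C_\eta L^{-1/N}\int_Qe\dd x .
\]
By Lemma~\ref{l:tail} and $e\le2W+\xi_+$, these points have
$\mu^\eps$-measure at most $C\eta+C_\eta L^{-1/N}+o(1)$. Therefore
\begin{equation}\label{fewbad}
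 \lim_{L\to\infty}\limsup_{\eps\to0}\mu^\eps(\{x\in U\text{ not good}\})=0 .
\end{equation}

Let $x$ be good, and put $g(r)=\mu^\eps(B_r(x))-\int_{B_r(x)}P\dd y$. For
small $\eps$, $g(r)$ lies between $\frac12\mu^\eps(B_r(x))$ and
$2\mu^\eps(B_r(x))$. Multiply the equation of Lemma~\ref{l:force} by
$y-x$ and integrate over $B_r(x)$. Using $\mathsf S\le eI$, \eqref{stress}
and \eqref{good}, we find for a.e.~$r<r_0$
\[
 rg'\ge(N-1)g-\Theta(B_r(x))-r\int_{B_r(x)}|F|\dd y
 \ge(N-1-2\eps^a-2Lr)\,g .
\]
Integrate from $\eps$ to $r$. Since $\eps^a\log\eps\to0$, we get
$\mu^\eps(B_r(x))\ge c_Lr^{N-1}$ for $\eps\le r<r_0$.

Let $A_L$ be the closed set of accumulation points of good points as
$\eps\to0$. At its points $\mu(\overline B_r(x))\ge c_Lr^{N-1}$ for
$r<r_0$. A compact subset of $U\setminus A_L$ eventually contains no good
point, so \eqref{fewbad} gives $\mu(U\setminus A_L)\to0$ as $L\to\infty$.
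Hence $\mu$ has positive lower $(N-1)$-density $\mu$-a.e.

\smallskip
\emph{Step 2: equipartition and rectifiability.} Let $\Xi\le\mu$ and
$\mathbf G$ be weak limits in $\Omega$ of $\xi_-m$ and of
$|F|\dd x+|D^2u|^2m$. Test the equation of Lemma~\ref{l:force} with radial
fields and pass to the limit. For balls in $\Omega$ with a fixed center we
obtain, in the sense of distributions in $r$,
\[
 r\frac{\mathrm d}{\mathrm dr}\mu(B_r)\ge(N-1)\mu(B_r)+\Xi(B_r)-r\,\mathbf G(B_r).
\]
At $\mu$-a.e.\ center the ratio $\mathbf G(B_r)/\mu(B_r)$ stays bounded,
and $\Xi(B_r)/\mu(B_r)$ tends to $2\gamma:=\mathrm d\Xi/\mathrm d\mu$. If
$\gamma>0$, then $\mu(B_r)=O(r^{N-1+\gamma})$. By Step~1 this happens only
on a $\mu$-null set, so $\Xi=0$ and $|\xi|m\to0$ locally.

Now $e=|Du|^2-\xi$ and $\mathsf S=|Du|^2(I-\nu\otimes\nu)-\xi I$. So a
limit $\mathsf V_t$ of the varifolds has weight $\mu$ and satisfies
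$\|\delta\mathsf V_t\|\le\mathbf G$. It is rectifiable by (A).

\smallskip
\emph{Step 3: integrality.} At $\mu$-a.e.\ point $x_0$ we have
$\mathbf G(B_r(x_0))=O(r^{N-1})$, and $\mathsf V_t$ has a tangent plane
with multiplicity $\theta\in(0,\infty)$. Take this plane to be
$\{y_N=0\}$, write $y=(y',y_N)$, and fix a small $\eta$.

The substitution $x=x_0+ry$ replaces $\eps$ by $\eps/r$. It multiplies the
measures $m$ and $|P|\dd x$ by $r^{1-N}$, and $|F|\dd x$ by $r^{2-N}$. A
diagonal choice of $r\to0$ and $\eps/r\to0$ gives a new sequence, denoted
as before, with the following properties in $\{|y'|<2,\ |y_N|<2\}$:
\begin{gather*}
 e\,m\to\theta\Hn\res\{y_N=0\},\qquad
 \int(|\xi|+|D'u|^2)\dd m+\int(|P|+|F|)\dd y\to0,\\
 \int_{\{|y_N|>1/2\}}e\dd m\to0,\qquad
 \int(e+|D^2u|^2)\dd m\le C,\qquad \int_{\{|u|\ge1-\eta\}}e\dd m\le C\eta .
\end{gather*}
Here $D'$ is the gradient in $y'$. The last bound comes from
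Lemma~\ref{l:tail}, and $C$ does not depend on $\eta$.

Let $0\le\zeta\in C_c^\infty(-1,1)$ equal $1$ on $[-\frac12,\frac12]$, and
set $g(y')=(c_0\eps)^{-1}\int\zeta(y_N)e\dd y_N$. Integrate the first
$N-1$ equations of Lemma~\ref{l:force} against $\zeta$. This gives
$\nabla'g=\Div' A+A_0$, with $A,A_0\to0$ in $L^1$. By (B), $g\to\theta$ in
$L^1(\{|y'|<1\})$.

By Chebyshev's inequality we can now choose points $y'_\eps$ for which the
functions $U(z)=u(y'_\eps,\eps z)$, $|z|<2/\eps$, satisfy
\begin{gather*}
 \int\big(\tfrac12U'^2+W(U)\big)\to c_0\theta,\qquad
 \int\big|\tfrac12U'^2-W(U)\big|\to0,\\
 \int U''^2\le C,\qquad
 \int_{\{|U|\ge1-\eta\}}\big(\tfrac12U'^2+W(U)\big)\le C\eta,
\end{gather*}
and have vanishing energy on $\{|z|>1/\eps\}$. Then $U$ and $U'$ are
uniformly bounded and equicontinuous, so $\frac12U'^2-W(U)\to0$ uniformly.
Consequently each component of $\{|U|<1-\eta\}$ is an interior interval on
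which $U$ passes monotonically between $-1+\eta$ and $1-\eta$. It carries
energy $c_0+O(\eta^2)+o(1)$. The number of components is thus bounded, and
$\dist(\theta,\mathbb Z)\le C\eta$. As $\eta$ is arbitrary, $\theta$ is an
integer.
\end{proof}

By \eqref{en} and Fatou's lemma, the hypothesis of
Proposition~\ref{p:static} holds for a.e.~$t$. Moreover, the set of times
at which $\|\omega(t)\|>K$ has measure at most $C/K^2$. We apply dominated
convergence outside that set and then let $K\to\infty$. With
$\mathcal Q=(0,\infty)\times\Omega$, we obtain
\begin{equation}\label{spacetime}
 |\xi|\dd m\dd t\to0\ \text{ locally in }\mathcal Q,\qquad
 \iint\mathsf S:\nabla X\dd m\dd t\to\int_0^\infty\delta\mathsf V_t(X)\dd t
\end{equation}
for all $X\in C_c^\infty(\mathcal Q;\RN)$, along the whole subsequence of
\S\ref{ss:comp}.

\section{The singular limit}\label{s:lim}

We write $L^r_\eps$ for $L^r((0,\infty)\times\RN;\dd m\dd t)$. We set
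$v=0$ for $t<\eps^2$. Then $v$ and $\omega$ are bounded in $L^2_\eps$.

\subsection{Convergence across the interface}
On $\{x\in\Omega:|u|<1\}$ define
\[
 z=q^{-1}(u),\qquad n=Dz=Du/q'(z).
\]
Then
\begin{equation}\label{zn}
 \xi=\tfrac12q'(z)^2(|n|^2-1),\qquad
 q'(z)\,Dn=M+W'(u)(1-|n|^2)\,\nu\otimes\nu .
\end{equation}
Given $R$ and a compact subset of $\mathcal Q$, let $Z$ be the part of
that subset where $|z|\le R$. By \eqref{en}, the measure of $Z$ for
$\dd m\dd t$ is bounded.

\begin{lemma}\label{l:Dn}
We have $\one_{Z\cap\{|n|\le R\}}Dn\to0$ in $L^1_\eps$. Moreover, there is
$\theta_R>0$ such that $\one_{Z\cap\{||n|-1|\le\theta_R\}}Dn\to0$ in
$L^2_\eps$.
\end{lemma}

\begin{proof}
Integrate \eqref{flat} in time, with $\phi^2\zeta(u)=1$ on $Z$. By
\eqref{en}, $\delta\to0$ in $L^1_{\rm loc}[0,\infty)$. Together with
\eqref{H2}, this gives
$\limsup\iint_{Z\cap\{|\xi|<\gamma/2\}}|b|^2\le C\gamma$. By
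\eqref{spacetime} the rest of $Z$ has vanishing measure, and $\one_ZM$ is
bounded in $L^2_\eps$. As $\gamma$ is arbitrary, $\one_Zb\to0$ in
$L^1_\eps$, for every choice of $Z$.

Now use \eqref{flat} again, with $\gamma=\gamma_0$. Its right side tends
to zero after integration in time. So $M\to0$ in $L^2_\eps$ on
$Z\cap\{|\xi|<\gamma_0/2\}$, and hence in $L^1_\eps$ on $Z$. The claims
follow from \eqref{zn} and \eqref{spacetime}.
\end{proof}

Let $\Sigma=\mathcal Q\times\R\times\RN$. For $\Phi\in C_c(\Sigma)$, let
$[\Phi]$ be the function $\Phi(t,x,z(t,x),n(t,x))$, extended by zero. Along
a subsequence there is a Radon measure $\lambda$ on $\Sigma$ such that
\[
 \iint[\Phi]\dd m\dd t\to\int\Phi\dd\lambda\qquad\text{for all }\Phi\in C_c(\Sigma).
\]
By \eqref{zn} and \eqref{spacetime}, $\lambda$ is concentrated on
$\{|n|=1\}$. For $\Phi\in C^1_c(\Sigma)$, the chain rule and
Lemma~\ref{l:Dn} give
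\begin{equation}\label{chain}
 D[\Phi]-[n\,\partial_z\Phi]=\eps[\nabla_x\Phi]+Dn\,[\nabla_n\Phi]\to0
 \qquad\text{in }L^1_\eps .
\end{equation}
Apply the $i$-th component of \eqref{chain} to $n_i\Phi$, sum over $i$ and
integrate. We get $\int\partial_z\Phi\dd\lambda=0$. Hence
\begin{equation}\label{product}
 \lambda=c_0^{-1}\dd z\otimes\Lambda
\end{equation}
for a measure $\Lambda$ on $\mathcal Q\times\mathbb S^{N-1}$.

Let $g_\eps\in L^2_\eps$ and $g\in L^2(\lambda)$. We write
$g_\eps\Rightarrow g$ if for every $\eta>0$ there is
$\Phi\in C^1_c(\Sigma)$ with
\[
 \limsup_{\eps\to0}\|g_\eps-[\Phi]\|_{L^2_\eps}+\|g-\Phi\|_{L^2(\lambda)}<\eta .
\]
Note that $\|[\Phi]\|_{L^2_\eps}\to\|\Phi\|_{L^2(\lambda)}$. By the Riesz
theorem, along a subsequence there are $v_0,\omega_0\in L^2(\lambda)$ such
that
\begin{equation}\label{weak}
 \iint v\,g_\eps\dd m\dd t\to\int v_0\,g\dd\lambda,\qquad
 \iint\omega\,g_\eps\dd m\dd t\to\int\omega_0\,g\dd\lambda
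\end{equation}
whenever $g_\eps\Rightarrow g$.

\begin{lemma}\label{l:calc}
{\rm(a)} If $g_\eps\Rightarrow g$ and $a\in C_c^\infty(0,\infty)$, then
$a(|D|)g_\eps\Rightarrow a(|\partial_z|)g$.

{\rm(b)} The marginal of $\Lambda$ on $\mathcal Q$ is $\mu_t\dd t$. For
$X\in C_c^\infty(\mathcal Q;\RN)$,
\[
 X\cdot Du\Rightarrow q'(z)\,X\cdot n,\qquad
 |D|^{-s}(X\cdot Du)\Rightarrow\vartheta(z)\,X\cdot n .
\]
\end{lemma}

\begin{proof}
(a) The multipliers are uniformly bounded, so it suffices to take
$g_\eps=[\Phi]$ with $\Phi\in C^1_c(\Sigma)$. For $y\in\RN$ let
$\Phi^y(t,x,z,n)=\Phi(t,x,z+y\cdot n,n)$. By \eqref{chain}, the derivative
of
\[
 \theta\mapsto[\Phi^{(1-\theta)y}](t,x+\theta\eps y)
\]
tends to zero in $L^1_\eps$, uniformly in $\theta\in[0,1]$. Hence
$[\Phi](t,x+\eps y)-[\Phi^y](t,x)\to0$ in $L^1_\eps$, and by boundedness
in $L^2_\eps$.

Integrate this in $y$ against the Schwartz kernel $\mathsf k$ of
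$a(|\nabla|)$, after approximating $\mathsf k$ in $L^1$ by compactly
supported kernels. We obtain
$a(|D|)[\Phi]\Rightarrow\int\mathsf k(y)\Phi^y\dd y$. On $\{|n|=1\}$ the
last function equals $a(|\partial_z|)\Phi$.

(b) On compact subsets of $\mathcal Q$, the integral of $|Du|^2$ over
$\{|u|\ge q(R)\}$ is at most $C(1-q(R))+o(1)$, by Lemma~\ref{l:tail}. Its
integral over $\{|z|\le R,\ |n|\ge2\}$ tends to zero, by \eqref{zn} and
\eqref{spacetime}. Cutting off $q'(z)X\cdot n$ in $z$ and $n$ therefore
proves the first convergence. In the same way, for
$\phi\in C_c(\mathcal Q)$,
\[
 \iint\phi\dd\mu_t\dd t=\lim\iint\phi|Du|^2\dd m\dd t
 =\int\phi\,q'(z)^2\dd\lambda=\int\phi\dd\Lambda .
\]

Choose $a_R\in C_c^\infty(0,\infty)$ with $0\le a_R(r)\le r^{-s}$, and with
equality on $[1/R,R]$. By \eqref{lowfreq} with $h=2^j\eps$, the part of
$X\cdot Du$ at frequencies $\eps|k|\le2^{-j}$ has squared norm at most
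$C2^{-j}$ in $L^2_\eps$. Consequently
\[
 \big\|(|D|^{-s}-a_R(|D|))(X\cdot Du)\big\|_{L^2_\eps}^2
 \le CR^{-2s}+C\sum_{2^{j+1}\ge R}2^{(2s-1)j}.
\]
Since $s<1/2$, this tends to zero as $R\to\infty$, uniformly in $\eps$.
Also $a_R(|\partial_z|)q'\to\vartheta$ in $L^2(\R)$. So the second
convergence follows from the first one and from (a).
\end{proof}

We can now show that, in the limit, the profile moves by translation only.

\begin{lemma}\label{l:V}
There is $V=V(t,x,n)\in L^2(\Lambda)$ such that
\[
 v_0=-V\,q'(z),\qquad \omega_0=\alpha^{-1}V\,\vartheta(z).
\]
\end{lemma}

\begin{proof}
Let $\Phi\in C_c^\infty(\Sigma)$ be supported in
$\{|z|\le R,\ ||n|-1|\le\theta_R\}$, and set $\Psi=\frac12(|n|^2-1)\Phi$.
Put $y=v/q'(z)$. By \eqref{action}, the chain rule gives
\[
 \eps\,\partial_t[\Psi]=\eps[\partial_t\Psi]+[\partial_z\Psi]\,y+[\nabla_n\Psi]\cdot Dy .
\]
Integrating, and then integrating by parts in $x$, we obtain
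\[
 \iint y\,\big([\partial_z\Psi]-D\cdot[\nabla_n\Psi]\big)\dd m\dd t=O(\eps).
\]
By the second part of Lemma~\ref{l:Dn}, the convergence \eqref{chain}
holds in $L^2_\eps$ for the components of $\nabla_n\Psi$. On $\{|n|=1\}$ we
have $\partial_z\Psi=0$ and
$n\cdot\partial_z\nabla_n\Psi=\partial_z\Phi$. Passing to the limit,
\[
 \int\frac{v_0}{q'(z)}\,\partial_z\Phi\dd\lambda=0 .
\]
The restriction on the support of $\Phi$ is immaterial, because $\lambda$
lives on $\{|n|=1\}$. By \eqref{product}, $v_0/q'$ does not depend on $z$.
This is the first formula.

Now let $\Phi\in C^1_c(\Sigma)$, $a\in C_c^\infty(0,\infty)$ and
$\phi\in C_c^\infty(\mathcal Q)$. Take $g=\phi\,a(|D|)[\Phi]$ in
\eqref{sys}. By \eqref{comm}, commuting $|D|^s$ with $\phi$ costs
$O(\eps^s)$. Lemma~\ref{l:calc}(a) and \eqref{weak} give
\[
 \int\phi\,v_0\,a(|\partial_z|)\Phi\dd\lambda
 =-\alpha\int\phi\,\omega_0\,|\partial_z|^sa(|\partial_z|)\Phi\dd\lambda .
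\]
Taking the Fourier transform in $z$, we get
$\hat v_0=-\alpha|k|^s\hat\omega_0$. This is the second formula.
\end{proof}

\subsection{Proof of Theorem \ref{th:brakke}}
Part (i) and the integrality have already been proved. Let
$X\in C_c^\infty(\mathcal Q;\RN)$. By \eqref{stress} and Plancherel's
identity,
\[
 -\iint\mathsf S:\nabla X\dd m\dd t=\iint w\,X\cdot Du\dd m\dd t
 =\iint\omega\,|D|^{-s}(X\cdot Du)\dd m\dd t .
\]
Pass to the limit by \eqref{spacetime} and Lemmas~\ref{l:calc}
and~\ref{l:V}. The choice \eqref{alpha} of $\alpha$ gives
\[
 -\int_0^\infty\delta\mathsf V_t(X)\dd t
 =\frac1\alpha\int V\vartheta^2\,X\cdot n\dd\lambda=\int V\,X\cdot n\dd\Lambda .
\]
Thus, for a.e.~$t$, the varifold $\mathsf V_t$ has a mean curvature $H$,
namely the conditional expectation of $Vn$ given $(t,x)$ with respect to
$\Lambda$.

Let $\phi$ and $0<t_1<t_2$ be as in (iii). In the remaining formulas all
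integrals are restricted to $t_1<t<t_2$. The inequality
$\omega^2\ge2\omega[\Phi]-[\Phi]^2$ shows that
$\liminf\iint\phi\,\omega^2\ge\int\phi\,\omega_0^2\dd\lambda$. By
Lemma~\ref{l:V} and Jensen's inequality,
\begin{equation}\label{lsc}
 \liminf_{\eps\to0}\alpha\iint\phi\,\omega^2\dd m\dd t
 \ge\int\phi\,V^2\dd\Lambda\ge\iint\phi|H|^2\dd\mu_t\dd t .
\end{equation}
With $\phi=1$ this is the bound on $H$ in (ii). Next, approximate
$\one_{(t_1,t_2)}\nabla\phi$ in $L^2(0,\infty;C(\overline\Omega))$ by
smooth fields with compact support in $\mathcal Q$.
Lemmas~\ref{l:calc} and~\ref{l:V} then give
\begin{equation}\label{transport}
 -\iint v\,\nabla\phi\cdot Du\dd m\dd t\to\int V\,\nabla\phi\cdot n\dd\Lambda
 =\iint\nabla\phi\cdot H\dd\mu_t\dd t .
\end{equation}
Finally, integrate \eqref{locen} over $(t_1,t_2)$. The error in
\eqref{locdis} vanishes by Lemma~\ref{l:bulk}. So \eqref{lsc} and
\eqref{transport} yield \eqref{brakke}. This proves (ii) and (iii).
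\qed

\subsection{Proof of Theorem \ref{th:level}}
It is enough to identify the limit along any subsequence given by
Theorem~\ref{th:brakke}. Put
$\tilde\mu_t=\mu_t-\frac12\Hn\res\partial\Omega$. By \eqref{lower},
\eqref{enid} and \eqref{wp},
\[
 \tilde\mu_t\ge|\nabla\chi(t)|\res\Omega,\qquad
 \tilde\mu_t(\overline\Omega)\le\Hn(\partial E).
\]
Since $\chi(t)\to\one_E$, lower semicontinuity shows that
$\tilde\mu_t\to\tilde\mu_0:=\Hn\res\partial E$ as $t\searrow0$.

We first show that the boundary layer emits no interface. Let
$0<3\eta<\dist(\mathcal K,\partial\Omega)$, and let $d$ be the
mollification of $\dist(\cdot,\mathcal K)$ at radius $\eta$. It is convex,
and $0\le d-\dist(\cdot,\mathcal K)\le\eta$. Take a smooth nondecreasing
$g\ge0$ which vanishes exactly on $[0,\eta]$, is convex on $[0,2\eta]$, and
is constant on $[3\eta,\infty)$. Then $\phi=g(d)$ is admissible in
Theorem~\ref{th:brakke}(iii), and $\nabla^2\phi\ge-C\phi I$. Hence
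\[
 \int\nabla\phi\cdot H\dd\mu_t=-\delta\mathsf V_t(\nabla\phi)\le C\int\phi\dd\tilde\mu_t .
\]
As $\int\phi\dd\tilde\mu_0=0$, Gronwall's lemma gives
$\int\phi\dd\tilde\mu_t=0$. Letting $\eta\searrow0$, we find
$\supp\tilde\mu_t\subset\mathcal K$. Thus $(\tilde\mu_t)_{t\ge0}$ is an
integral Brakke flow in $\RN$, and (C) gives
$\supp\tilde\mu_t\subset\Gamma_t$.

The function $\chi$ takes two values and is continuous in time. So it is
locally constant on every relatively open subset of space-time on which
$\nabla\chi=0$. It therefore vanishes outside $\mathcal K$ and, extended by
zero, is constant on each component $O$ of
$\{\varphi\ne0\}\subset[0,\infty)\times\RN$.

Each such $O$ meets $\{t=0\}$. Indeed,
$(|\varphi|-\eta)_+\sign\varphi$ is a viscosity solution which vanishes
near the relative boundary of $O$, so it remains a solution when set to
zero on $O$. Letting $\eta\searrow0$, we see that $\varphi(1-\one_O)$ is a
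solution. If $O$ missed $\{t=0\}$, this would contradict uniqueness. It
follows that $2\chi-1=\sign\varphi$ where $\varphi\neq0$.

Suppose now that the flow is smooth on $[0,t]$, with mean curvature
$H_\Gamma$. On that interval $\tilde\mu_r\ge\Hn\res\Gamma_r$ and
$\supp\tilde\mu_r=\Gamma_r$. Testing $\delta\mathsf V_r$ with an extension
of $H_\Gamma$ gives
$\int H\cdot H_\Gamma\dd\tilde\mu_r=\int|H_\Gamma|^2\dd\tilde\mu_r$. Hence
$\int|H|^2\dd\tilde\mu_r\ge\int_{\Gamma_r}|H_\Gamma|^2$. By \eqref{brakke}
with $\phi=1$,
\[
 \tilde\mu_t(\RN)\le\Hn(\partial E)-\int_0^t\!\!\int_{\Gamma_r}|H_\Gamma|^2\dd\Hn\dd r=\Hn(\Gamma_t).
\]
Therefore $\tilde\mu_t=\Hn\res\Gamma_t$.
\qed

\subsection{Proof of Theorem \ref{th:sharp}}\label{ss:sharp}
Suppose that such a sequence $\beta_\eps$ exists. Take $x_0=0$ and $R$
small, with $B_{2R}\Subset\Omega$. The constants below do not depend on
$R$. The limit ball reaches the radius $R/2$ at time $T=3R^2/(8(N-1))$.
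By \eqref{enid} and the convergence of the energies, for small $\eps$,
\begin{equation}\label{diss}
 \beta_\eps\int_0^T\|w\|_\X^2\dd t\le CR^{N-1}.
\end{equation}
Let $\phi(x)=\phi_1(x/R)$, where $\phi_1\in C_c^\infty(B_2)$ equals $1$ on
$B_{3/2}$. Then $\|\phi\|_\X^2=CR^{N-2s}$. Testing \eqref{eq:1} with
$\phi$, we obtain for small $\eps$
\[
 cR^N\le\int(u(0)-u(T))\phi\dd x\le C\big(\beta_\eps R^{N-1}\,T\,R^{N-2s}\big)^{1/2}.
\]
Hence $\liminf\beta_\eps\ge cR^{2s-1}$.

For the opposite bound take $X=\phi(x)x$. Neither \eqref{lowfreq} nor
\eqref{stress} depends on the value of $s$. Rescale to $R=1$ and sum
\eqref{lowfreq} over dyadic $h$. The sum converges because $1<2s<N$, and
for $\eps<R$ it gives
\[
 \|(-\Delta)^{-s/2}(X\cdot\nabla u)\|_2^2\le
 CR^{N+2s}\big(1+R^{1-N}\mu^\eps_t(B_{2R})\big).
\]
On $B_{3R/2}$ we have $\mathsf S:\nabla X=\tr\mathsf S\ge NW(u)$. The
energy in $B_{2R}\setminus B_{3R/2}$ tends to zero. By the Cauchy-Schwarz
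inequality applied to $\nabla G(u)$, we have
$\liminf\int_{B_{3R/2}}W(u)\dd m\ge\frac14\Hn(\Gamma_t)$ for $0<t\le T$.
So, by \eqref{stress} and \eqref{diss}, for small $\eps$,
\[
 cR^{N-1}T\le-\int_0^T\!\!\int w\,X\cdot\nabla u\dd x\dd t
 \le C\big(\beta_\eps^{-1}R^{N-1}\,T\,R^{N+2s}\big)^{1/2}.
\]
Hence $\limsup\beta_\eps\le CR^{2s-1}$. Letting $R\searrow0$ gives
$\beta_\eps\to0$, which contradicts the lower bound for a fixed $R$.
\qed

\end{document}
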